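\documentclass[11pt]{amsart}
\usepackage[a4paper,text={155mm,230mm},centering]{geometry}
\usepackage{amssymb,booktabs,enumitem}
\usepackage[bookmarks]{hyperref}
\setlist[enumerate,1]{font=\upshape}

\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\cA{\mathcal{A}}
\def\cD{\mathcal{D}}
\def\bs{\mathbf{s}}
\def\e{\varepsilon}
\def\sm{\smallsetminus}
\def\tilde{\widetilde}

\begin{document}

\title{Doubly slicing knots in high dimensions is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For each $n\ge 3$ and each polynomial $P$ with integer coefficients, we construct a knotted $n$-sphere in $S^{n+2}$ that is doubly slice if and only if $P$ has an integer zero. Therefore no algorithm decides whether an $n$-knot is doubly slice, in the smooth or in the topological category. The obstruction comes from products in the twisted cohomology of the surgery manifold of the knot.

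We also show that all of these knots are stably doubly slice. Hence a stably doubly slice $n$-knot need not be doubly slice, which answers a question of Orson for every $n\ge 3$.

Finally, for $n\ge 4$ we find algebraically doubly slice $n$-knots with infinite cyclic group that are not doubly slice, which answers a question of Orson and Powell.
\end{abstract}
\maketitle

\section{Introduction}\label{section:introduction}

An \emph{$n$-knot} is an oriented $n$-sphere embedded in $S^{n+2}$. It is \emph{slice} if it is the equatorial cross-section of an $(n+1)$-knot in $S^{n+3}$, and \emph{doubly slice} if that $(n+1)$-knot can be chosen to be unknotted. Fox \cite{Fox} asked which classical knots are doubly slice, and the question makes sense for every $n$.

In high dimensions, the slice knots have been known since the 1960s. Every even-dimensional knot is slice \cite{Kervaire}, and for odd $n\ge 3$ an $n$-knot is slice exactly when its Seifert form is metabolic \cite{Levine69}. No comparable description of the doubly slice knots has been found, and this is regarded as one of the main open problems of high-dimensional knot theory \cite{Orson,Orson-Powell}. In this paper we show that for $n\ge3$ there is no effective description.

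\subsubsection*{Conventions}
Manifolds are oriented. The knots we construct are smooth, and topological embeddings are locally flat. Homology has integer coefficients unless others are shown. We write $-K$ for the reversed mirror image of $K$. An algorithm receives a knot as a triangulated pair.

\subsubsection*{The doubly slice problem}

An odd-dimensional doubly slice knot has a hyperbolic Seifert form, and for high-dimensional simple knots the converse holds \cite{Sumners,Kearton}. For general knots there are further obstructions. Levine \cite{Levine83} and Orson \cite{Orson} obtained them from the infinite cyclic cover, Ruberman \cite{Ruberman83,Ruberman88} from Casson--Gordon invariants, and Orson and Powell \cite{Orson-Powell} from $L^2$-signatures.

Let $M(K)$ be the result of surgery on $K$, zero-framed if $n=1$. Following Kim and Kim \cite{Kim-Kim}, we call an embedding of manifolds an \emph{$H_1$-embedding} if it is an isomorphism on first homology. They proved that a classical knot $K$ is topologically doubly slice precisely when $M(K)$ has an $H_1$-embedding in $S^1\times S^3$. They also showed that the Seifert form and the embeddability of the prime power branched covers do not settle the question. One may ask whether any computable invariants can settle it. The following theorem gives the answer for $n\ge 3$.

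\begin{theoremalpha}\label{theorem:undecidable}
Let $n\ge 3$. There is an algorithm that constructs, from a polynomial $P$ with integer coefficients, a smooth $n$-knot $K_P$ for which the following are equivalent.
\begin{enumerate}
\item $P$ has an integer zero.
\item $K_P$ is smoothly doubly slice.
\item $K_P$ is topologically doubly slice.
\item $M(K_P)$ has a topological $H_1$-embedding in $S^1\times S^{n+2}$.
\end{enumerate}
In particular, no algorithm decides whether an $n$-knot is smoothly doubly slice, and none decides whether it is topologically doubly slice.
\end{theoremalpha}

The last sentence follows from the unsolvability of Hilbert's tenth problem \cite{Matiyasevich}.

\begin{remark}\label{remark:main}
\begin{enumerate}
\item Nabutovsky and Weinberger \cite{NW} used the knot group to show that unknottedness is undecidable for $n\ge3$. The source of undecidability here is different, since the group of $K_P$ does not depend on $P$ (Remark~\ref{remark:group}).
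\item Theorem~\ref{theorem:undecidable} says nothing about $n=1$ or $n=2$. Our construction of slice disks uses the Whitney trick in dimension $n+3$, on submanifolds of codimension at least three.
\end{enumerate}
\end{remark}

\subsubsection*{Stably doubly slice knots}

A knot $K$ is \emph{stably doubly slice} if $K\# J$ is doubly slice for some doubly slice knot $J$. This means that $K$ is trivial in the double concordance group. Orson \cite[Question~1.1]{Orson} asked whether a stably doubly slice $n$-knot must be doubly slice. This is so for high-dimensional simple knots of odd dimension, by work of Bayer-Fluckiger and Stoltzfus \cite{BFS}, and Orson proved the corresponding algebraic statement for Blanchfield complexes. We show that it fails for knots.

\begin{theoremalpha}\label{theorem:stable}
For every $n\ge 3$ and every $P$, the knot $K_P$ is smoothly stably doubly slice. In particular, there are smooth $n$-knots $K$ and $J$ such that $J$ and $K\#J$ are smoothly doubly slice, while $K$ is not topologically doubly slice.
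\end{theoremalpha}

Thus every homomorphism on the double concordance group vanishes on all the knots $K_P$.

\subsubsection*{Knots with infinite cyclic group}

The signature obstructions mentioned above need a nonabelian knot group. Orson and Powell \cite[Question~1.1]{Orson-Powell} asked whether an algebraically doubly slice knot with group $\Z$ must be doubly slice. Our obstruction also answers this question.

\begin{theoremalpha}\label{theorem:cyclic}
For every $n\ge 4$, there is a smooth $n$-knot with group $\Z$ that is not topologically doubly slice, but has the same Seifert matrices in all degrees as a smoothly doubly slice knot.
\end{theoremalpha}

\subsubsection*{Ideas of the proofs}

A double slicing splits each Alexander module as a direct sum. Suppose that the pushoff of a sphere in a Seifert hypersurface contains a Whitehead product of two meridians, and that the eigenvalues of the deck transformation on the meridians multiply to its eigenvalue on the sphere. Then the splitting must respect this product. We use such products to require that the two summands be invariant under prescribed matrices. The existence of a splitting of this kind can encode any Diophantine equation, and every solution gives a double slicing by the Whitney trick.

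The closest earlier obstruction is that of Park and Powell \cite{Park-Powell}, who restrict the triple linking numbers of derivatives of classical doubly slice knots. Products in cohomology are also a standard obstruction to codimension one embeddings; see \cite{Hillman}. Diophantine equations were encoded by Whitehead products in \cite{CKMVW}, and were applied to embedding problems in \cite{Manin-Weinberger}.

\medskip
The paper is organized as follows. Section~\ref{section:seifert} describes the Seifert hypersurfaces that we use. Section~\ref{section:criterion} gives a sufficient condition for double sliceness, and Section~\ref{section:obstruction} gives the obstruction. Section~\ref{section:diophantine} reduces Hilbert's tenth problem to linear algebra. Theorems~\ref{theorem:undecidable}, \ref{theorem:stable} and~\ref{theorem:cyclic} are proved in Sections~\ref{section:undecidable}, \ref{section:stable} and~\ref{section:cyclic}, respectively.

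\section{Seifert hypersurfaces}\label{section:seifert}

In this section, we build Seifert hypersurfaces from standard pieces, and we compute their pushoffs and Alexander modules. From now on $n\ge 3$.

\subsection{Moves and blocks}

Let $1\le d\le n-1$. Embed $S^d\times S^{n+1-d}$ in $S^{n+2}$ as the boundary of a tubular neighborhood of an unknotted $(n+1-d)$-sphere, with the negative normal pointing inward, and remove an open disk. The spheres $e=S^d\times *$ and $f=*\times S^{n+1-d}$ meet in one point. We call them \emph{partners} and write $e^*=f$ and $f^*=e$. Each is framed by its product framing in the hypersurface, followed by the positive normal.

Let $V$ be a boundary connected sum of such pieces, lying in disjoint balls. We regard $V$ as a disk with one thin handle for each of these \emph{basis spheres}. Let $C=S^{n+2}\sm V$, and let $g^\pm\subset C$ be the pushoffs of a basis sphere $g$. Let $\mu(g)\subset C$ be a meridian of the handle of $g^*$. It is a sphere of the same dimension as $g$, and the classes $\mu(g)$ form a basis of $\tilde H_*(C)$. The spheres $e^-$ and $f^+$ bound disks in $C$ over which their framings extend. We orient the meridians so that $e^+\simeq\mu(e)$ and $f^-\simeq-\mu(f)$.

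We change the embedding of $V$ by three kinds of moves. Each adds small standardly framed spheres to the core of the handle of a basis sphere $g$, by connected sum. We call $g$ the \emph{target} of the move.

\smallskip\noindent\emph{Crossing change.}
Here $\dim h=\dim g$ and $h^*\ne g$, and we add a copy of $\pm\mu(h)$ along an arc. The move takes place in a ball around the arc, which meets $V$ in one strand of $g$ and one strand of $h^*$. It is undone by a framed regular homotopy in which these strands cross once. If either strand is erased, it is undone by an isotopy.

\smallskip\noindent\emph{Loop move.}
Here $\dim g=\dim h=2$ and $c$ is a basis circle. We make two crossing changes of opposite signs, where the second arc is parallel to the first except that it runs once around $\mu(c)$. Together they add the Whitehead product
\[
\pm[\mu(c),\mu(h)]=\pm\bigl(\mu(c)\cdot\mu(h)-\mu(h)\bigr).
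\]

\smallskip\noindent\emph{Whitehead move.}
Here $\dim c=2$, $\dim h=j$ and $\dim g=j+1$, where $2\le j\le n-2$. Take a ball that meets $V$ in strands of $c^*$ and $h^*$. Choose coordinates $(y_1,y_2,z,z')\in\R^2\times\R^j\times\R\times\R^{n-j-1}$ in which these strands are $\{y_1=0,\ z=1\}$ and $\{y_2=0,\ z=-1\}$. We add the sphere
\[
S_0=\bigl\{\,|y_1|^2+|y_2|^2=1,\ \ z=2(|y_2|^2-|y_1|^2),\ \ z'=0\,\bigr\}.
\]
This is the Borromean construction of \cite{Haefliger}. The sphere $S_0$ meets the half-spaces $\{y_1=0,\ z\ge1\}$ and $\{y_2=0,\ z\le-1\}$ in a standardly framed Hopf link. By the Pontryagin--Thom construction, it represents $\pm[\mu(c),\mu(h)]$ in the complement of the two strands. Its pushoff in a $z'$-direction represents the same class in the complement of the two strands and $S_0$. If either strand is erased, we can move $S_0$ to one of the levels $z=\pm2$, where it bounds a flat disk. So the move is then undone by an isotopy.

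\smallskip
We say that a loop move or Whitehead move \emph{encircles} $c^*$ and $h^*$.

Let $S$ be an $r\times r$ integer matrix with $\det S(S-I)\ne0$. A \emph{block} of degree $d$ with matrix $S$ consists of $r$ pairs $(e_i,f_i)$ with $\dim e_i=d$, together with crossing changes that add $(S-I)_{ij}$ copies of $\mu(e_j)$ to $e_i$. It has two \emph{halves}. The half $\Gamma=\{e_i\}$ has degree $d$ and matrix $S$. The half $\Gamma^*=\{f_i\}$ has degree $n+1-d$ and matrix $I-S^T$. We denote the block also by $\Gamma$.

From now on, $V$ is a boundary connected sum of blocks, altered by loop moves and Whitehead moves made in disjoint balls. Its boundary is an $n$-knot $K$. We put each block of degree one in its own ball, and let $\Theta$ be the complement of these balls. All the other blocks and all connecting arcs lie in $\Theta$, apart from the excursions around $\mu(c)$ in loop moves. The handles in $\Theta$ have cores of codimension at least three, so $\Theta\cap C$ is simply connected. We use this set to base homotopy classes.

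\begin{lemma}\label{lemma:pushoff}
Let $\{g_i\}$ be a half of degree $d$ with matrix $S$. Suppose that $2\le d\le n-1$ and that no move encircles $g_i$. Then in $\pi_d(C)$,
\[
g_i^+=\sum_j S_{ij}\,\mu(g_j)+\omega_i,\qquad
g_i^-=\sum_j (S-I)_{ij}\,\mu(g_j)+\omega_i,
\]
where $\omega_i$ is the sum of the Whitehead products added by the moves with target $g_i$. In $H_d(C)$, these formulas hold for every basis sphere, with $\omega_i=0$.
\end{lemma}

\begin{proof}
Before any move is made, each pushoff of $g_i$ is homotopic in $C$ to a point or to $\pm\mu(g_i)$. The trace of this homotopy is a disk or a punctured disk of codimension at least two. By general position, it meets the ball of a move only if that move involves the handle of $g_i$, and then only near its boundary. So the new class is the old class plus one term for each such ball. This term is the class of the pushed-off strand, closed up along the disk.

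In a crossing change the two closed-up strands form a standardly framed Hopf link. The term is then a meridian of the other strand, based along the arc, and its sign is given by the linking number. In a Whitehead move with target $g_i$, the term is the class of the pushoff of $S_0$. This proves the first statement. The second holds because loop moves and Whitehead moves change no linking numbers.
\end{proof}

\subsection{Alexander modules}

Let $\tilde M$ be the infinite cyclic cover of $M=M(K)$. Fix a lift of the complement of $V$, and choose the deck transformation $t$ so that $g^+=tg^-$. For $1\le d\le n$, the Mayer--Vietoris sequence gives
\[
H_d(\tilde M)=\bigoplus_{\Gamma\text{ a half of degree }d}\cA(\Gamma),
\]
where $\cA(\Gamma)$ is the $\Z[t^{\pm1}]$-module generated by the $\mu(g_i)$, $g_i\in\Gamma$, with relations $g_i^+=tg_i^-$. The element $t-1$ acts invertibly on $\cA(\Gamma)$, and $\bs=t/(t-1)$ acts by
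\[
\bs\,\mu(g_i)=\sum_jS_{ij}\,\mu(g_j).
\]
Thus $\cA(\Gamma)$ is obtained from $\Z^r$ by inverting $S(S-I)$, and it is a subgroup of $\Q^r$. An eigenvalue $s$ of $\bs$ corresponds to the eigenvalue
\[
\lambda(s)=\frac{s}{s-1}
\]
of $t$. Note that $\lambda(s)\ne1$ and $\lambda(1-s)=\lambda(s)^{-1}$.

We use two types of blocks. A \emph{scalar block} has matrix $sI$. Its \emph{label} is the integer $s\ne0,1$, and its module is $\Z[1/s(s-1)]^r$.

A \emph{star} has distinct integer \emph{labels} $s_1,\dots,s_k\ne0,1$. Choose distinct primes $p_i$ not dividing $s_i(s_i-1)$, and a large integer $s_0$ with $s_0\equiv s_i \bmod p_i$ for all $i$. The star $\Gamma$ has spheres $e_0,\dots,e_k$, and its matrix is defined by
\[
\bs\,\mu(e_i)=s_i\,\mu(e_i)\quad(i\ge1),\qquad
\bs\,\mu(e_0)=s_0\,\mu(e_0)+\sum_{i\ge1}\mu(e_i).
\]
For $i\ge1$ we label $e_i$ by $s_i$ and $f_i$ by $1-s_i$, and we write $e_i=\Gamma(s_i)$ and $f_i=\Gamma^*(1-s_i)$. The spheres $e_0$ and $f_0$ are unlabeled. The two spheres of a scalar block of rank one are also labeled, by $s$ and $1-s$.

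\begin{lemma}\label{lemma:star}
\begin{enumerate}
\item Let $g$ be a sphere with label $s$. There is an eigenvector of $\bs$ with eigenvalue $s$ that is a nonzero integer multiple of $\mu(g)$, plus possibly $\mu(f_0)$. There is also an eigenvector $\alpha_g\in H^*(\tilde M;\Q)$ with eigenvalue $s$ such that $\alpha_g(\mu(g))=1$, and $\alpha_g(\mu(h))=0$ if $h$ is any other labeled sphere or lies in another half.
\item If $\Gamma=\{e_0,\dots,e_k\}$ is a star, then $\cA(\Gamma)$ is indecomposable.
\end{enumerate}
\end{lemma}

\begin{proof}
For a scalar block, (1) is clear. For $g=e_i$ in a star, take the vector $\mu(e_i)$, and put $\alpha_g(\mu(e_0))=1/(s_i-s_0)$. For $g=f_i$, take the vector $(s_i-s_0)\mu(f_i)+\mu(f_0)$, and put $\alpha_g(\mu(f_0))=0$.

For (2), let $\pi$ be an idempotent endomorphism of $\cA(\Gamma)$. It acts on the rational eigenline for $s_i$ by some $\delta_i\in\{0,1\}$. The eigenline for $s_0$ is spanned by $\mu(e_0)+\sum_{i\ge1}\mu(e_i)/(s_0-s_i)$, so
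\[
\pi\mu(e_0)=\delta_0\,\mu(e_0)+\sum_{i\ge1}\frac{\delta_0-\delta_i}{s_0-s_i}\,\mu(e_i).
\]
The matrices $S$ and $S-I$ act on the quotient of $\Z^{k+1}$ given by the coordinates $0$ and $i$, and their determinants there are prime to $p_i$. So the $i$th coordinate of every element of $\cA(\Gamma)$ has denominator prime to $p_i$. Since $p_i$ divides $s_0-s_i$, we get $\delta_i=\delta_0$ for all $i$. Hence $\pi$ is $0$ or $1$.
\end{proof}

\section{A criterion for double sliceness}\label{section:criterion}

In this section, we give a sufficient condition for a knot to be doubly slice. It is a relative form of a familiar construction; compare \cite{Sumners} and the elementary tangles of \cite{AKMR}.

A \emph{geometric basis} of a hypersurface is a collection of framed pairs of partner spheres that exhibits it as a boundary connected sum of punctured products of two spheres. A \emph{framed disk} is a disk together with an extension of the framing of its boundary.

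\begin{lemma}\label{lemma:criterion}
Let $V_0\natural V'\subset S^{n+2}$ be a Seifert hypersurface, where $\partial V_0$ is smoothly doubly slice. Suppose that a geometric basis of $V'$ is divided into two links $L_+$ and $L_-$, each containing one sphere from every pair. If each $L_\pm$ bounds disjoint framed disks in $(S^{n+2}\sm V_0)\times[0,1)$, then $\partial(V_0\natural V')$ is smoothly doubly slice.
\end{lemma}

\begin{proof}
Let $\Sigma\subset S^{n+3}$ be an unknotted sphere that meets a bicollar $S^{n+2}\times[-1,1]$ of the equator in $\partial V_0\times[-1,1]$. Start with $V'\times[-\frac12,\frac12]$. Attach handles to its top along $L_+$ and to its bottom along $L_-$, and embed them using the framed disks, placed above level $\frac12$ and below level $-\frac12$. Call the result $Z$.

Each basis sphere gives a handle of $V'\times[-\frac12,\frac12]$, and this handle is cancelled by the new handle attached along that sphere. So $Z$ is an $(n+2)$-ball. It meets $\Sigma$ in an $(n+1)$-disk $\Delta\subset\partial Z$, which is the product of $[-\frac12,\frac12]$ with the disk along which $V'$ is joined to $V_0$. Replacing $\Delta$ by the rest of $\partial Z$ changes $\Sigma$ by an isotopy. The new sphere meets the equator in $\partial(V_0\natural V')$.
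\end{proof}

If $V_0$ is a small disk, then disks of codimension at least two can be made to miss $V_0\times[0,1)$ by general position. In this case we only need $L_\pm$ to bound disjoint framed disks in $S^{n+2}\times[0,1)$.

\section{An obstruction from Whitehead products}\label{section:obstruction}

In this section, we study the consequences of an $H_1$-embedding of $M=M(K)$, where $K=\partial V$ is as in Section~\ref{section:seifert}. We assume that $V$ is \emph{separated}, meaning that two different halves of the same degree have no eigenvalue in common.

If $K$ is topologically doubly slice, then $M$ has an $H_1$-embedding in $S^1\times S^{n+2}$. Indeed, the unknotted sphere has a normal bundle \cite{KS}, and $M$ is the boundary of the exterior of either of its two halves. This exterior lies in the exterior $S^1\times D^{n+2}\subset S^1\times S^{n+2}$ of the sphere.

Now fix any $H_1$-embedding of $M$ in $S^1\times S^{n+2}$. A generator of $H_1(S^1\times S^{n+2})$ lies in $M$ and can be pushed off $M$, so $M$ separates. Let $E_+$ and $E_-$ be the two sides, and let $\tilde E_\pm$ be their infinite cyclic covers. For $1\le d\le n$, the Mayer--Vietoris sequence gives
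\begin{equation}\label{equation:splitting}
H_d(\tilde M)\cong H_d(\tilde E_+)\oplus H_d(\tilde E_-).
\end{equation}
Let $N_\e$ be the kernel of the map to $H_d(\tilde E_\e)$, for $\e=\pm$. Then $H_d(\tilde M)=N_+\oplus N_-$. A class in $H^d(\tilde M;\Q)$ extends over $\tilde E_\e$ exactly when it vanishes on $N_\e$, and the extension is unique. Since $V$ is separated, every endomorphism of $H_d(\tilde M)$ preserves each $\cA(\Gamma)$. Therefore
\begin{equation}\label{equation:summand}
\cA(\Gamma)=(\cA(\Gamma)\cap N_+)\oplus(\cA(\Gamma)\cap N_-).
\end{equation}

The label of a labeled sphere $g$ is a simple eigenvalue in its degree. So $\alpha_g$ extends over exactly one of the two covers $\tilde E_\e$, and the corresponding eigenline dies in the other. We then say that $g$ \emph{lies on side $\e$}.

For $\lambda\in\Q\sm\{0\}$ and a space $E$ with an infinite cyclic cover $\tilde E$, let $H_*(E;\lambda)$ and $H^*(E;\lambda)$ be the homology and cohomology of the complex $C_*(\tilde E;\Q)/(t-\lambda)$. Cup products multiply the parameters $\lambda$. By the Wang sequence, every $\lambda$-eigenvector of $t$ in $H^*(\tilde E;\Q)$ comes from $H^*(E;\lambda)$.

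\begin{lemma}\label{lemma:sides}
\begin{enumerate}
\item The labeled spheres $e_1,\dots,e_k$ of a star all lie on the same side.
\item Labeled partners $g$ and $g^*$ lie on opposite sides.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from \eqref{equation:summand} and Lemma~\ref{lemma:star}(2).

For (2), let $\hat V\subset M$ be the closed hypersurface obtained by capping off $V$. By Milnor duality \cite{Milnor}, the cup product evaluated on a lift of $\hat V$ is a perfect $t$-invariant pairing between $H^d(\tilde M;\Q)$ and $H^{n+1-d}(\tilde M;\Q)$. The classes $\alpha_g$ and $\alpha_{g^*}$ belong to simple eigenvalues $\lambda$ and $\lambda^{-1}$ of $t$, so their product is nonzero on $\hat V$.

If both extended over $\tilde E_\e$, they would come from $H^*(E_\e;\lambda)$ and $H^*(E_\e;\lambda^{-1})$. Their product would be a class in $H^{n+1}(E_\e;\Q)$ that is nonzero on $\hat V$. But $\hat V$ is dual in $M$ to a generator of $H^1(M)$, which extends over $E_\e$. So $\hat V$ is null-homologous in $E_\e$, a contradiction.
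\end{proof}

Let $a\in\pi_{p}(C)$ and $b\in\pi_{q}(C)$, and let $\alpha,\beta\in H^*(\tilde M;\Q)$ have positive degrees with sum $p+q$. Pull $\alpha$ and $\beta$ back to $S^p\vee S^q$, extend them over $S^p\times S^q$, and evaluate their product on the fundamental class. We denote the result by
\[
\langle\alpha,\beta;a,b\rangle=\pm\alpha(a)\beta(b)\pm\alpha(b)\beta(a).
\]
The signs depend only on the degrees, and terms whose degrees do not match are zero.

\begin{lemma}\label{lemma:product}
Let $2\le d\le n-1$, and let $\Sigma$ be a $d$-sphere mapped into $V$ such that in $\pi_d(C)$,
\[
\Sigma^+=su+\omega,\qquad \Sigma^-=(s-1)u+\omega,\qquad \omega=\sum_k[a_k,b_k],
\]
where $s\ne0,1$ is an integer. Let $\alpha\in H^p(\tilde E_\e;\Q)$ and $\beta\in H^q(\tilde E_\e;\Q)$ be eigenvectors of $t$ with eigenvalues $\lambda'$ and $\lambda''$, where
\[
1\le p\le q,\qquad p+q=d+1,\qquad \lambda'\lambda''=\lambda(s).
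\]
If $u=0$ in $H_d(\tilde E_\e;\Q)$, then $\sum_k\langle\alpha,\beta;a_k,b_k\rangle=0$.
\end{lemma}

\begin{proof}
Write $\lambda=\lambda(s)$ and $E=E_\e$. Note that $\lambda'\ne1$, by \eqref{equation:splitting}. Lift $\alpha$ and $\beta$ to $H^p(E;\lambda')$ and $H^q(E;\lambda'')$.

Let $\Pi_k$ be the product of the spheres on which $a_k$ and $b_k$ are defined. Then $[a_k,b_k]$ is the boundary of the map from the punctured product $\Pi_k^\circ$ that retracts it to the wedge and applies $a_k\vee b_k$. Join the homotopies in the hypothesis by the cylinder through $V$ from $\Sigma^+$ to $t\Sigma^-$. We obtain a map
\[
F=(S^d\times I)\,\#\,\bigl(\#_k\Pi_k\bigr)\,\#\,\bigl(\#_k{-\Pi_k}\bigr)\longrightarrow\tilde M .
\]
Its ends are $su$ and $(s-1)tu$. The summand $\Pi_k$ is mapped by $a_k\vee b_k$, and $-\Pi_k$ is mapped by $ta_k\vee tb_k$.

Let $T$ be obtained by attaching the two ends of $F$ to a single $d$-sphere, by maps of degrees $s$ and $s-1$. We get a map $T\to M$, and we give $T$ the induced infinite cyclic cover. Since $s=(s-1)\lambda$, the manifold $F$ defines a class $[F]\in H_{d+1}(T;\lambda)$. We evaluate $\alpha\cup\beta$ on $[F]$ in two ways.

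Let $T_0\subset T$ be the complement of the interiors of the punctured products. Up to homotopy, $T_0$ is obtained by attaching cells of dimension at least $d$ to a circle that maps to a generator of $H_1(M)$. Since $p<d$ and $\lambda'\ne1$, we have $H^p(T_0;\lambda')=0$. Hence $\alpha$ comes from $H^p(T,T_0;\lambda')$, and $\alpha\cup\beta$ can be evaluated separately on the punctured products. This gives
\[
(\alpha\cup\beta)[F]=\pm(1-\lambda'\lambda'')\sum_k\langle\alpha,\beta;a_k,b_k\rangle .
\]

On the other hand, the connecting map $H_{d+1}(E;\lambda)\to H_d(\tilde E;\Q)$ of the Wang sequence sends the image of $[F]$ to $\pm(s-1)u=0$. So this image comes from $H_{d+1}(\tilde E;\Q)$. By \eqref{equation:splitting}, that group is spanned by translates of meridians. These are spheres, so $\alpha\cup\beta$ vanishes on them. Thus $(\alpha\cup\beta)[F]=0$, and the lemma follows since $\lambda'\lambda''\ne1$.
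\end{proof}

We next use Whitehead moves to tie the side of a $2$-sphere to the side of an $(n-1)$-sphere. Let $n\ge4$. Let $G$ be a star of degree two whose labels include $3,-3,2,-1$. Let $x$ be an $(n-1)$-sphere with label $3$ in the half $\Gamma^*$ of some star $\Gamma$ of degree two.

\begin{definition}\label{definition:ladder}
A \emph{ladder from $G$ to $x$} consists of the following blocks and moves. Put $s^{(j)}=(-1)^{n-1-j}\cdot3$. Let $x_2=G(s^{(2)})$ and $x_{n-1}=x$. For $3\le j\le n-2$, add a scalar block of rank one, degree $j$ and label $s^{(j)}$, and let $x_j$ be its sphere with this label. For $2\le j\le n-2$, make a Whitehead move that adds $\pm[\mu(c_j),\mu(x_j)]$ to $x_{j+1}$, where $c_j=G(2)$ if $s^{(j+1)}=3$, and $c_j=G(-1)$ otherwise.
\end{definition}

In degrees $3,\dots,n-2$, the halves of a ladder have eigenvalues $\pm3$ for the $x_j$, and $-2$ or $4$ for the $x_j^*$. So they satisfy the separation condition.

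\begin{lemma}\label{lemma:ladder}
Suppose that $V$ contains a ladder from $G$ to $x$. Suppose also that no move encircles any of $x_3,\dots,x_{n-1}$, and that these are the targets of no other loop moves or Whitehead moves. Then $x$ lies on the same side as the labeled spheres of $G$.
\end{lemma}

\begin{proof}
Let the labeled spheres of $G$, including $x_2$, lie on side $\e$. Assume that $x_j$ lies on side $\e$ and $x_{j+1}$ does not. Let $u$ be the eigenvector for $x_{j+1}$ in Lemma~\ref{lemma:star}(1), so that $u$ dies in $\tilde E_\e$. Let $\Sigma$ be the corresponding combination of basis spheres. By Lemma~\ref{lemma:pushoff}, its pushoffs have the form required in Lemma~\ref{lemma:product}, with $\omega$ a nonzero multiple of $[\mu(c_j),\mu(x_j)]$.

Take $\alpha=\alpha_{c_j}$ and $\beta=\alpha_{x_j}$. The eigenvalue condition holds, since $\lambda(2)\lambda(-3)=\lambda(3)$ and $\lambda(-1)\lambda(3)=\lambda(-3)$. But $\langle\alpha,\beta;\mu(c_j),\mu(x_j)\rangle=\pm1$, which contradicts Lemma~\ref{lemma:product}. The lemma follows by induction on $j$.
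\end{proof}

\section{Invariant splittings and Hilbert's tenth problem}\label{section:diophantine}

In this section, we formulate the problem in linear algebra that our knots will encode.

\begin{definition}
A \emph{datum} $\cD=(A_1,A_2,A_3,A_4;w,\varphi)$ of rank $r$ consists of four $r\times r$ integer matrices and two vectors in $\Z^r$. A \emph{splitting} of $\cD$ over a subring $R$ of $\Q$ is a decomposition $R^r=U^+\oplus U^-$ such that
\[
A_iU^+\subset U^+\quad(i=1,2,3),\qquad A_4U^-\subset U^-,\qquad w\in U^-,\qquad \varphi\cdot U^-=0 .
\]
\end{definition}

We need the following fact, due to Robinson \cite{Robinson}.

\begin{lemma}\label{lemma:robinson}
For $\xi\in\Q$, the equation $a^2+b^2-3c^2=2+3\xi^2$ has a rational solution if and only if the denominator of $\xi$ is prime to $6$.
\end{lemma}

\begin{proof}
The form on the left is anisotropic exactly at the primes $2$ and $3$. By the Hasse--Minkowski theorem, it represents a nonzero rational number if and only if that number is not three times a square in $\Q_2$ or in $\Q_3$. If $p\in\{2,3\}$ divides the denominator of $\xi$, then $1+2/(3\xi^2)$ is a square in $\Q_p$, so $2+3\xi^2$ is three times a square. If the denominator is prime to $6$, then $2+3\xi^2$ is a $3$-adic unit, and it is $2$-adically congruent to $2$ modulo $4$ or to $5$ modulo $8$. So it is not three times a square in either field.
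\end{proof}

\begin{proposition}\label{proposition:datum}
From a polynomial $P$ with integer coefficients, one can compute a datum $\cD_P=(A_1,A_2,A_3,A_4;w,\varphi)$ with the following properties.
\begin{enumerate}
\item If $P$ has an integer zero, then $\cD_P$ splits over $\Z$.
\item If $\cD_P$ splits over $\Z[\frac16]$, then $P$ has an integer zero.
\item Let $\cD_P'=(A_1,A_2,A_3,0;0,0)$. The direct sum $\cD_P\oplus\cD_P'$ always splits over $\Z$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $P=P(\xi_1,\dots,\xi_l)$, and consider the system
\[
P(\xi)=0,\qquad a_i^2+b_i^2-3c_i^2=(2+3\xi_i^2)z^2\quad(1\le i\le l),\qquad z^2=1+z_1^2+z_2^2+z_3^2+z_4^2 .
\]
If $P$ has an integer zero, then the system has an integer solution, by Lemma~\ref{lemma:robinson} and the four square theorem. In a solution over $\Z[\frac16]$ we have $z\ne0$, so each $\xi_i$ is an integer by Lemma~\ref{lemma:robinson}.

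By adding unknowns for products, we may replace this system by one of degree at most two, in $N$ unknowns. Use coordinates $x^0,\dots,x^N$ on $\Z^{N+1}$. Let $Q_1,\dots,Q_k$ be the following integer bilinear forms on $\Z^{N+1}$. For each equation, take one form $Q$ such that $Q(x,x)$ is its homogenization of degree two. Take also the forms $x^0y^j-x^jy^0$ for $1\le j\le N$. The system is solvable over a subring $R$ of $\Q$ if and only if
\begin{equation}\label{equation:bilinear}
Q_i(x,y)=0\quad(1\le i\le k)\qquad\text{for some }x,y\in R^{N+1}\text{ with }x^0=y^0=1 .
\end{equation}

Let $r=(k+1)(N+1)$, and write elements of $R^r$ as $(x_1,\dots,x_k;\eta)$, with $x_i$ and $\eta$ in $R^{N+1}$. Define
\begin{align*}
A_1(x_1,\dots,x_k;\eta)&=(x_k,x_1,\dots,x_{k-1};0),\\
A_2(x_1,\dots,x_k;\eta)&=(x_1,0,\dots,0;0),\\
A_3(x_1,\dots,x_k;\eta)&=\Bigl(0,\dots,0;\sum_iQ_i^Tx_i\Bigr),
\end{align*}
where $(Q_i^Tx)\cdot y=Q_i(x,y)$. Let $W\subset R^r$ be given by $x_1^0=\dots=x_k^0=0$ and $\eta^1=\dots=\eta^N=0$. Order the standard basis as $\iota_1,\dots,\iota_r$, so that $\iota_1,\dots,\iota_q$ span $W$. Define $A_4\iota_j=\iota_{j-1}$, where $\iota_0=0$, and put $w=\iota_q$ and $\varphi=\iota_{q+1}$.

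The only $A_4$-invariant subspaces of $\Q^r$ are the spans of initial segments of this basis. So a direct summand $U^-$ of $R^r$ satisfies the three conditions on $U^-$ exactly when $U^-=W$.

Now let $U^+$ be a complement of $W$. The matrix $A_1^k$ is the projection that kills $\eta$. Hence $U^+$ is invariant under $A_1$ and $A_2$ exactly when $U^+=Y^k\oplus Y'$ for some submodules $Y$ and $Y'$ of $R^{N+1}$. Such a module is a complement of $W$ exactly when
\[
Y=Rx,\qquad Y'=\{\eta\mid\eta\cdot y=0\}
\]
for some $x$ and $y$ with $x^0=y^0=1$. It is then invariant under $A_3$ exactly when $Q_i(x,y)=0$ for all $i$. Thus $\cD_P$ splits over $R$ if and only if \eqref{equation:bilinear} holds. This proves (1) and (2).

For (3), let $W'\subset\Z^r$ be spanned by $\iota_{q+1},\dots,\iota_r$. In $\Z^r\oplus\Z^r$, let $U^+$ be the diagonal and let $U^-=W\oplus W'$. These are complementary, since $W$ and $W'$ are complementary in $\Z^r$. The diagonal is invariant under $A_i\oplus A_i$. The module $U^-$ is invariant under $A_4\oplus0$, contains $(w,0)$, and is annihilated by $(\varphi,0)$.
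\end{proof}

\section{Undecidability of double sliceness}\label{section:undecidable}

In this section, we associate a knot with each datum and prove Theorem~\ref{theorem:undecidable}.

\subsection{The knot of a datum}

Let $\cD=(A_1,A_2,A_3,A_4;w,\varphi)$ be a datum of rank $r$. We form $V$ from the following blocks.
\begin{itemize}
\item Scalar blocks $Y_0,Y_1,Y_2,Y_3,Y_4$ of degree two and rank $r$, with labels $4,6,7,8,16$.
\item A star $B$ of degree two, with labels $5$ and $-2$.
\item A star $D_+$ of degree one, with labels $-9,-7,-6,6,7,8,10$.
\item A star $D_-$ of degree one, with labels $-5,-4,5,9,16$.
\item If $n\ge4$, a star $G$ of degree two with labels $3,-3,2,-1$, and a ladder from $G$ to $B^*(3)$.
\end{itemize}
We choose the unlabeled eigenvalues $s_0$ of the stars to be large and distinct. Then $V$ is separated. For $n=3$ this requires comparing the starred halves as well, since they also have degree two. Their small eigenvalues are $-3,-5,-6,-7,-15$ for the $Y_i^*$, and $-4,3$ for $B^*$.

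We single out two labeled $2$-spheres,
\[
v_-=B(5),\qquad v_+=\begin{cases}B^*(3)&\text{if }n=3,\\ G(3)&\text{if }n\ge4.\end{cases}
\]
By a \emph{vertex} we mean one of the seven lists of $2$-spheres $Y_0,\dots,Y_4$, $\{v_+\}$, $\{v_-\}$. Each vertex has a label.

Table~\ref{table:arrows} lists twelve \emph{arrows} $v\to v'$ between vertices. Each has an integer matrix $A$ and a labeled circle $c$, and its \emph{sign} is $\e$ if $c$ belongs to $D_\e$. Let $h_j$ be the spheres of $v$, and let $g_i$ be those of $v'$. For each arrow we make loop moves that add
\[
\sum_jA_{ij}\,[\mu(c),\mu(h_j)]
\]
to $g_i$, for every $i$. We denote the boundary of the resulting hypersurface by $K(\cD)$.

\begin{table}[ht]
\begin{tabular}{llll@{\qquad\qquad}llll}
\toprule
arrow & labels & $A$ & $c$ & arrow & labels & $A$ & $c$\\
\midrule
$Y_0\to Y_1$ & $4,6$ & $I$ & $D_+(-9)$ & $Y_1\to Y_0$ & $6,4$ & $A_1$ & $D_+(10)$\\
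$Y_0\to Y_2$ & $4,7$ & $I$ & $D_+(-7)$ & $Y_2\to Y_0$ & $7,4$ & $A_2$ & $D_+(8)$\\
$Y_0\to Y_3$ & $4,8$ & $I$ & $D_+(-6)$ & $Y_3\to Y_0$ & $8,4$ & $A_3$ & $D_+(7)$\\
$Y_0\to Y_4$ & $4,16$ & $I$ & $D_-(-4)$ & $Y_4\to Y_0$ & $16,4$ & $A_4$ & $D_-(5)$\\
$v_-\to Y_0$ & $5,4$ & $w$ & $D_-(16)$ & $Y_0\to v_+$ & $4,3$ & $\varphi^T$ & $D_-(9)$\\
$v_+\to v_-$ & $3,5$ & $1$ & $D_-(-5)$ & $v_-\to v_+$ & $5,3$ & $1$ & $D_+(6)$\\
\bottomrule
\end{tabular}
\smallskip
\caption{The arrows.}\label{table:arrows}
\end{table}

The table has the following properties. Different arrows use different circles. If an arrow goes from label $s$ to label $s'$, then its circle has label $s''=s'(s-1)/(s-s')$, which means that
\begin{equation}\label{equation:resonance}
\lambda(s'')\lambda(s)=\lambda(s') .
\end{equation}
Moreover, no target of a loop move or Whitehead move is encircled, and neither is any unlabeled sphere of a star.

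The results below hold for any choice of the arcs allowed in Section~\ref{section:seifert}. We make all choices by a fixed rule, so that a triangulation of $(S^{n+2},K(\cD))$ can be computed from $\cD$.

\begin{remark}\label{remark:group}
Handles whose cores have dimension between $2$ and $n-1$ affect neither $\pi_1(V)$ nor $\pi_1(C)$. So the group of $K(\cD)$ is determined by $D_+$ and $D_-$, and it does not depend on $\cD$.
\end{remark}

\subsection{From embeddings to splittings}

\begin{proposition}\label{proposition:necessary}
If $M(K(\cD))$ has an $H_1$-embedding in $S^1\times S^{n+2}$, then $\cD$ splits over $\Z[\frac16]$.
\end{proposition}

\begin{proof}
We use the notation of Section~\ref{section:obstruction}. For a vertex $v$ with spheres $h_j$, consider the eigenvectors $\beta\in H^2(\tilde M;\Q)$ that belong to the label of $v$ and extend over $\tilde E_\e$. Let $U_v^\e$ be the space of the vectors $(\beta(\mu(h_j)))_j$. Thus $U^\e_{v_\pm}$ is $\Q$ if $v_\pm$ lies on side $\e$, and is zero otherwise.

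We claim that for every arrow $v\to v'$ with matrix $A$ and circle $c$,
\begin{equation}\label{equation:arrow}
AU_v^\e\subset U_{v'}^\e\qquad\text{if $c$ lies on side }\e .
\end{equation}
Let $\beta$ give the vector $y\in U_v^\e$, and let $x$ be an integer vector that annihilates $U^\e_{v'}$. We must show that $x^TAy=0$.

Suppose first that $v'$ is a scalar block, with spheres $g_i$. Then $u=\sum x_i\mu(g_i)$ dies in $H_2(\tilde E_\e;\Q)$. By Lemma~\ref{lemma:pushoff} and \eqref{equation:resonance}, we can apply Lemma~\ref{lemma:product} to $\Sigma=\sum x_ig_i$, $\alpha=\alpha_c$ and $\beta$. The class $\alpha_c$ vanishes on the loops used by all the other arrows. So the sum in that lemma is $\pm x^TAy$, and it is zero.

If $v'$ is $\{v_\pm\}$, we may assume that $x\ne0$, so that this sphere does not lie on side $\e$. We argue in the same way, with $u$ the eigenvector of Lemma~\ref{lemma:star}(1). The sum is then a nonzero multiple of $Ay$. This proves \eqref{equation:arrow}.

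Next we determine the sides. By Lemma~\ref{lemma:sides}, the sphere $B^*(3)$ is on the side opposite to $B(-2)$, and hence opposite to $v_-$. For $n\ge4$, Lemma~\ref{lemma:ladder} shows that $B^*(3)$ and $v_+$ lie on the same side. So $v_+$ and $v_-$ lie on opposite sides for all $n\ge3$. We name the sides so that $v_\e$ lies on side $\e$.

All labeled circles of $D_+$ lie on one side, by Lemma~\ref{lemma:sides}(1). If this were side $-$, then \eqref{equation:arrow} for the arrow $v_-\to v_+$ would put $v_+$ on side $-$. So they lie on side $+$. In the same way, the arrow $v_+\to v_-$ shows that the labeled circles of $D_-$ lie on side $-$. Thus \eqref{equation:arrow} holds for each arrow with $\e$ equal to its sign.

The first three rows of Table~\ref{table:arrows} now show that $U_{Y_0}^+$ is invariant under $A_1$, $A_2$ and $A_3$. The fourth shows that $U_{Y_0}^-$ is invariant under $A_4$. The fifth shows that $w\in U^-_{Y_0}$ and $\varphi\cdot U^-_{Y_0}=0$.

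Finally, $\cA(Y_0)=R^r$ with $R=\Z[\frac16]$. Let $U^\e\subset R^r$ be the annihilator of $\cA(Y_0)\cap N_\e$. Then $R^r=U^+\oplus U^-$ by \eqref{equation:summand}, and $U^\e=R^r\cap U_{Y_0}^\e$. This is a splitting of $\cD$.
\end{proof}

\subsection{From splittings to double slicings}

\begin{proposition}\label{proposition:sufficient}
If $\cD$ splits over $\Z$, then $K(\cD)$ is smoothly doubly slice.
\end{proposition}

\begin{proof}
Let $\Z^r=U^+\oplus U^-$ be a splitting. Put $U^\e_{Y_i}=U^\e$ for all $i$, and put $U_{v_\e}^\e=\Z$ and $U_{v_{-\e}}^\e=0$. By inspection of Table~\ref{table:arrows},
\begin{equation}\label{equation:invariance}
AU_v^\e\subset U^\e_{v'}\qquad\text{for every arrow $v\to v'$ of sign $\e$ with matrix $A$.}
\end{equation}
We will apply Lemma~\ref{lemma:criterion}, with $V_0$ a small disk.

\smallskip\noindent\emph{Step 1: the links.}
Choose a basis $y_1,\dots,y_r$ of $\Z^r$ with each member in $U^+$ or $U^-$, and let $x_1,\dots,x_r$ be the dual basis. As an abstract manifold, the block $Y_i$ is the punctured boundary of $\natural^r(D^3\times S^{n-1})$. The spheres $e_j$ are the belt spheres of the $(n-1)$-handles, and the $f_j$ are parallel to their cores. By sliding these handles we obtain a new geometric basis $e(x_k),f(y_k)$, whose homology classes have coordinates $x_k$ and $y_k$.

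Each slide replaces one $f$-sphere by its tubed sum with a parallel copy of another, and does the same to one $e$-sphere. Hence the framed link $\{f(y_k)\}$ is isotopic in the block to a link of tubed sums of parallel copies of the $f_j$. The same holds for $\{e(x_k)\}$ and the $e_j$. If $y_k\in U^\e$, we put $f(y_k)$ in $L_\e$ and $e(x_k)$ in $L_{-\e}$.

For the other blocks, we put the halves $D_+^*$, $D_-$, $B$ and $G^*$, and the partners of the intermediate spheres of the ladder, in $L_+$. We put the remaining halves in $L_-$. In particular, $v_\e^*\in L_\e$ and $v_\e\in L_{-\e}$. We now have the following rule at all seven vertices.
\begin{equation}\label{equation:rule}
\parbox{0.85\textwidth}{A member of $L_\e$ that is a combination $x$ of the spheres of $v$ satisfies $x\cdot U_v^\e=0$. A member of $L_\e$ that is a combination $y$ of their partners satisfies $y\in U_v^\e$.}
\end{equation}

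\smallskip\noindent\emph{Step 2: immersed disks.}
Fix $\e$. Let $L$ be the framed link consisting of the members of $L_\e$ outside the blocks $Y_i$, together with all the spheres $e_j^-$ and $f_j$ of the blocks $Y_i$. If no moves had been made, $L$ would be a trivial framed link.

The target of each Whitehead move lies in $L_-$, and the two spheres it encircles lie in $L_+$. Also, $L$ contains only one half of each block other than the $Y_i$. So the Whitehead moves, and the crossing changes that define those blocks, are undone by an isotopy of $L$. We undo the remaining crossing changes by a regular homotopy, and cap off the resulting trivial link. This gives framed disks for $L$ in $S^{n+2}\times[0,1)$. They have one transverse double point for each remaining crossing change both of whose strands lie in $L$, and no other singularities. Each double point lies on a $3$-disk and a different $n$-disk.

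Push the spheres $e(x_k)$ of $L_\e$ to the negative side of $V$. By Step 1, the link $L_\e$ is then isotopic to a link obtained from $L$ by taking parallel copies and tubing them together. The corresponding parallel copies and boundary sums of the disks are framed disks for $L_\e$. Each is embedded, and different disks meet only in transverse double points.

\smallskip\noindent\emph{Step 3: removing the double points.}
The spheres of $D_\e^*$ bound disks of codimension two, which contain no double points. Let $\Omega$ be their complement in $S^{n+2}\times[0,1)$. It contains the simply connected set $\Theta\times[0,1)$, which we use for basing. We compute the intersection numbers of the other disks in $\Z[\pi_1(\Omega)]$.

The crossing changes that define a block $Y_i$ with label $s$ contribute $\pm(s-1)\,x\cdot y$ to the intersection of the disks for $e(x)$ and $f(y)$. This is zero by \eqref{equation:rule}.

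Now consider an arrow $v\to v'$ with matrix $A$ and circle $c$. Take a member of $L_\e$ that is a combination $x$ of the spheres of $v'$, and one that is a combination $y$ of the partners of the spheres of $v$. The arrow contributes
\[
\pm\bigl(\mu(c)^{\pm1}-1\bigr)\,x^TAy
\]
to the intersection of their disks. If the arrow has sign $\e$, then $x^TAy=0$ by \eqref{equation:invariance} and \eqref{equation:rule}. If it has sign $-\e$, then $c^*$ is not in $L_\e$, so $\mu(c)$ is trivial in $\pi_1(\Omega)$.

Thus all the intersection numbers vanish. The manifold $\Omega$ has dimension $n+3\ge6$, and all the disks in it have codimension at least three. The Whitney trick \cite[Chapter~5]{Wall} therefore removes all the double points, by isotopies of the individual disks relative to their boundaries. These isotopies carry the framings along. So $L_\e$ bounds disjoint framed disks, and Lemma~\ref{lemma:criterion} applies.
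\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:undecidable}]
Let $K_P=K(\cD_P)$. Condition (1) implies (2) by Propositions~\ref{proposition:datum}(1) and~\ref{proposition:sufficient}. Clearly (2) implies (3), and we saw at the start of Section~\ref{section:obstruction} that (3) implies (4). Condition (4) implies (1) by Propositions~\ref{proposition:necessary} and~\ref{proposition:datum}(2).
\end{proof}

\section{Stably doubly slice knots}\label{section:stable}

In this section, we prove Theorem~\ref{theorem:stable}.

\begin{proof}[Proof of Theorem~\ref{theorem:stable}]
Let $K=K_P$, with the Seifert hypersurface $V$ constructed above. Let $V'$ consist of second copies of the five blocks $Y_0,\dots,Y_4$. On $V'$ make the loop moves that Table~\ref{table:arrows} prescribes for the datum $\cD_P'$, using the circles of the stars $D_\pm$ in $V$. Then
\[
K'=\partial(V\natural V')
\]
is a knot of the form $K(\cD_P\oplus\cD'_P)$. It is smoothly doubly slice by Propositions~\ref{proposition:datum}(3) and~\ref{proposition:sufficient}.

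The two vectors of $\cD_P'$ are zero. So every crossing change that involves a handle of $V'$ is between an $e$-sphere of $V'$ and an $f$-sphere of $V'$, and it takes place in a ball disjoint from $V$. Let $L_+$ consist of the $e$-spheres of $V'$, and let $L_-$ consist of its $f$-spheres. For either link alone, all these crossing changes are undone by an isotopy in the complement of $V$. Hence each $L_\pm$ bounds disjoint framed disks in $(S^{n+2}\sm V)\times[0,1)$.

The knot $(-K)\#K$ is smoothly doubly slice, being a cross-section of the $1$-twist spin of $K$, which is unknotted \cite{Zeeman}. Apply Lemma~\ref{lemma:criterion} to $V_0=(-V)\natural V$, with $-V$ in a small ball away from the disks. We find that $(-K)\#K'$ is smoothly doubly slice. So $J=-K'$ and $K\#J$ are both smoothly doubly slice.

For the last statement, take $P$ without integer zeros and apply Theorem~\ref{theorem:undecidable}.
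\end{proof}

\section{Knots with infinite cyclic group}\label{section:cyclic}

In this section, we prove Theorem~\ref{theorem:cyclic}.

\begin{proof}[Proof of Theorem~\ref{theorem:cyclic}]
Let $V$ consist of a star $G$ of degree two with labels $3,-3,2,-1,-2$, and a ladder from $G$ to $G^*(3)$. Let $K=\partial V$. All the basis spheres have dimension between $2$ and $n-1$. So $V$ and $C$ are simply connected, and the group of $K$ is $\Z$.

Let $K_0$ be the knot obtained by omitting the Whitehead moves. By Lemma~\ref{lemma:pushoff}, it has the same Seifert matrices as $K$. It is smoothly doubly slice by Lemma~\ref{lemma:criterion}, with $L_+$ and $L_-$ consisting of the two halves of each block.

The hypersurface $V$ is separated, and the hypotheses of Lemma~\ref{lemma:ladder} hold, since the ladder does not use the meridian $\mu(G(-2))$. If $K$ were topologically doubly slice, that lemma would put $G^*(3)$ on the same side as $G(-2)$. These spheres are partners, which contradicts Lemma~\ref{lemma:sides}(2).
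\end{proof}

\begin{thebibliography}{CKM$^+$14}

\bibitem[AKMR18]{AKMR}
D.~Auckly, H.~J. Kim, P.~Melvin, and D.~Ruberman, \emph{Equivariant hyperbolization of $3$-manifolds via homology cobordisms}, arXiv:1804.03777.

\bibitem[BFS86]{BFS}
E.~Bayer-Fluckiger and N.~W. Stoltzfus, \emph{Stably hyperbolic $\varepsilon$-Hermitian forms and doubly sliced knots}, J. Reine Angew. Math. \textbf{366} (1986).

\bibitem[\v{C}KM$^+$14]{CKMVW}
M.~\v{C}adek, M.~Kr\v{c}\'al, J.~Matou\v{s}ek, L.~Vok\v{r}\'{\i}nek, and U.~Wagner, \emph{Extendability of continuous maps is undecidable}, Discrete Comput. Geom. \textbf{51} (2014), 24--66.

\bibitem[Fox62]{Fox}
R.~H. Fox, \emph{Some problems in knot theory}, Topology of 3-manifolds and related topics, Prentice-Hall, 1962, pp.~168--176.

\bibitem[Hae62]{Haefliger}
A.~Haefliger, \emph{Knotted $(4k-1)$-spheres in $6k$-space}, Ann. of Math. (2) \textbf{75} (1962), 452--466.

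\bibitem[Hil24]{Hillman}
J.~A. Hillman, \emph{Locally flat embeddings of 3-manifolds in $S^4$}, arXiv:2408.10535.

\bibitem[Kea75]{Kearton}
C.~Kearton, \emph{Simple knots which are doubly-null-cobordant}, Proc. Amer. Math. Soc. \textbf{52} (1975), 471--472.

\bibitem[Ker65]{Kervaire}
M.~A. Kervaire, \emph{Les n{\oe}uds de dimensions sup\'erieures}, Bull. Soc. Math. France \textbf{93} (1965), 225--271.

\bibitem[KK26]{Kim-Kim}
S.-G. Kim and T.~Kim, \emph{Doubly slicing knots and embedding 3-manifolds in 4-manifolds}, arXiv:2602.04334.

\bibitem[KS75]{KS}
R.~C. Kirby and L.~C. Siebenmann, \emph{Normal bundles for codimension 2 locally flat imbeddings}, Geometric topology, Lecture Notes in Math., vol.~438, Springer, 1975, pp.~310--324.

\bibitem[Lev69]{Levine69}
J.~Levine, \emph{Knot cobordism groups in codimension two}, Comment. Math. Helv. \textbf{44} (1969), 229--244.

\bibitem[Lev83]{Levine83}
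J.~Levine, \emph{Doubly sliced knots and doubled disk knots}, Michigan Math. J. \textbf{30} (1983), 249--256.

\bibitem[MW18]{Manin-Weinberger}
F.~Manin and S.~Weinberger, \emph{Algorithmic aspects of immersibility and embeddability}, arXiv:1812.09413.

\bibitem[Mat70]{Matiyasevich}
Yu.~V. Matiyasevich, \emph{The Diophantineness of enumerable sets}, Dokl. Akad. Nauk SSSR \textbf{191} (1970), 279--282.

\bibitem[Mil68]{Milnor}
J.~W. Milnor, \emph{Infinite cyclic coverings}, Conference on the Topology of Manifolds, Prindle, Weber \& Schmidt, 1968, pp.~115--133.

\bibitem[NW96]{NW}
A.~Nabutovsky and S.~Weinberger, \emph{Algorithmic unsolvability of the triviality problem for multidimensional knots}, Comment. Math. Helv. \textbf{71} (1996), 426--434.

\bibitem[Ors17]{Orson}
P.~Orson, \emph{Double $L$-groups and doubly slice knots}, Algebr. Geom. Topol. \textbf{17} (2017), 273--329.

\bibitem[OP21]{Orson-Powell}
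P.~Orson and M.~Powell, \emph{Doubly slice knots and metabelian obstructions}, J. Topol. Anal., doi:10.1142/S1793525321500229; arXiv:1909.08127.

\bibitem[PP22]{Park-Powell}
J.~Park and M.~Powell, \emph{A ribbon obstruction and derivatives of knots}, Israel J. Math. \textbf{250} (2022), 265--305.

\bibitem[Rob49]{Robinson}
J.~Robinson, \emph{Definability and decision problems in arithmetic}, J. Symbolic Logic \textbf{14} (1949), 98--114.

\bibitem[Rub83]{Ruberman83}
D.~Ruberman, \emph{Doubly slice knots and the Casson--Gordon invariants}, Trans. Amer. Math. Soc. \textbf{279} (1983), 569--588.

\bibitem[Rub88]{Ruberman88}
D.~Ruberman, \emph{The Casson--Gordon invariants in high-dimensional knot theory}, Trans. Amer. Math. Soc. \textbf{306} (1988), 579--595.

\bibitem[Sum71]{Sumners}
D.~W. Sumners, \emph{Invertible knot cobordisms}, Comment. Math. Helv. \textbf{46} (1971), 240--256.

\bibitem[Wal70]{Wall}
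C.~T.~C. Wall, \emph{Surgery on compact manifolds}, Academic Press, 1970.

\bibitem[Zee65]{Zeeman}
E.~C. Zeeman, \emph{Twisting spun knots}, Trans. Amer. Math. Soc. \textbf{115} (1965), 471--495.

\end{thebibliography}

\end{document}
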